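# Sierpiński carpet hyperbolic components are bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove McMullen's conjecture that a hyperbolic component of rational maps with Sierpiński carpet Julia sets has compact closure in moduli space. There is no restriction on the degree or on the critical orbits. The proof also applies when Fatou components touch, provided they form disjoint non-separating clusters, and it gives uniform polynomial-like bounds.

## 1. Introduction

Let $\mathrm{rat}_d$ be the space of rational maps of degree $d\ge2$ modulo Möbius conjugacy. A *hyperbolic component* is a connected component of the set of hyperbolic classes. It is *bounded* if its closure in $\mathrm{rat}_d$ is compact.

Deciding which components are bounded is a main purpose of the study of degenerating rational maps and their rescaling limits [Ki, N]. The central conjecture is McMullen's analogue [M2] of Thurston's compactness theorem for acylindrical 3-manifolds [T]. We prove it.

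**Theorem A.** *In every degree, every hyperbolic component whose Julia sets are Sierpiński carpets is bounded.*

We prove a more general statement. Define successively coarser partitions of the set of Fatou components into *classes*, and call the closure of the union of a class a *cluster*. In order $0$, each class is a single component. Two classes of order $r$ lie in the same class of order $r+1$ if their clusters are joined by a finite chain of clusters of order $r$ in which consecutive ones intersect. All clusters are continua.

Call $f$ *separated of order $r$* if its clusters of order $r$ are pairwise disjoint and each has nonempty connected complement. We then call these clusters *holes*. A carpet map is separated of order $0$, and its holes are the closures of its Fatou components. Higher orders allow, for instance, holes shaped like basilicas or rabbits.

**Theorem B.** *Let $\mathcal H$ be a hyperbolic component whose maps are separated of some order $r$. Then $\mathcal H$ is bounded. Moreover, there are $\mu>0$ and $\lambda>1$ such that for every $f\in\mathcal H$:*

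1. *Any two distinct holes are separated by an annulus of modulus at least $\mu$.*
2. *For each hole $U$ of period $p$, there is a polynomial-like restriction $f^p:\Delta'\to\Delta$ with filled Julia set $U$ and $\operatorname{mod}(\Delta\setminus\overline{\Delta'})\ge\mu$.*
3. *Every cycle that meets no hole has multiplier of absolute value at least $\lambda$.*

Theorem A follows from the case $r=0$. In that case, (3) says that no buried cycle becomes indifferent on $\partial\mathcal H$.

**Previous results.** Epstein [E] proved boundedness for quadratic components with two attracting cycles, neither of them fixed. Nie and Pilgrim proved analogues for quartic Newton maps [NP1], building on the analysis in [N], and for bicritical maps [NP2]. Luo [L] proved that quasi postcritically finite sequences in a carpet component are bounded.

The best previous result toward Theorem A is due to Dudko and Luo [DL]. They proved it, together with quadratic-like bounds, for components of *disjoint type*, meaning those with $2d-2$ distinct attracting cycles. In that case they also identified the closure with a closed polydisc; we do not address the topology of the closure. Kahn presented an approach to the general conjecture in lectures at MSRI in 2022 (see [DL, §1.1]). We know of no written account of it.

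**The method.** Remove the holes that meet the postcritical set, and let $L$ be the total hyperbolic length of the geodesics surrounding them. The main task is to bound $L$.

If $L$ is large, the remaining domain has long thin strips, and preimages of holes must run along them. This has two effects. Some hole has diameter at least a constant times $L$ in a natural hyperbolic disc around it. Also, distances of that size grow by a definite factor when this disc is pulled back. On the other hand, a periodic hole is built from attracting basins, so it has forward invariant subcontinua of intermediate sizes. One that is too small to be folded cannot grow under pullback. This contradiction (Lemmas 5.1 and 6.1) is the main new step.

The strips of §3 and the discs of §5 are versions of Kahn's canonical rectangles and pseudo-polynomial-like maps [K]. According to [DL], his 2022 approach also measures degeneration around small Julia sets. Lemma 4.1 is a form of the pull-off argument in [DL], and §7 follows Thurston's method [DH]. We prove these ingredients here.

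## 2. Conventions and standard facts

Hyperbolic metrics have curvature $-1$, and $\operatorname{mod}\{1<|z|<R\}=(\log R)/2\pi$. The annular cover associated with a closed geodesic of length $\ell$ has modulus $\pi/\ell$. This bounds the modulus of every annulus homotopic to the geodesic.

We use the band $\mathbb B=\{x+iy:|y|<\pi/2\}$ with metric $|d\zeta|/\cos y$ as a model of the hyperbolic plane. The real *axis* and the *verticals* are geodesics. The function $x$ is the nearest-point projection to the axis, and
$$\|dx\|_\zeta=1/\cosh\operatorname{dist}(\zeta,\mathbb R).\tag{2.1}$$

**(A) Schwarz lemma.** For each $R$ there is $\theta(R)<1$ with the following property. If a holomorphic map $h$ between hyperbolic surfaces omits a point within distance $R$ of $h(z)$, then $\|h'(z)\|\le\theta(R)$. To see this, lift to universal covers and factor through a punctured disc.

**(B) Blaschke products.** If $B$ is a proper holomorphic map of degree $\delta$ between hyperbolic discs, then
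$$\operatorname{dist}(z,B^{-1}(w))\le\operatorname{dist}(B(z),w)+\log\delta .$$
Indeed, take $w=0$ in the unit disc and put $t=\tanh(\frac12\operatorname{dist}(z,B^{-1}(0)))$. Then $|B(z)|\ge t^\delta$, and $\frac{1-t^\delta}{1+t^\delta}\le\delta\frac{1-t}{1+t}$.

**(C) Annuli** (see [M1, Chapter 2]).

- There is $\varepsilon_0>0$ such that primitive closed geodesics shorter than $\varepsilon_0$ are simple and pairwise disjoint.
- A simple closed geodesic of length $\ell$ has an embedded collar of modulus at least $\pi/\ell-1$.
- An annulus of large modulus $M$ separating $0$ from $\infty$ contains a round annulus centered at $0$ of modulus $M-O(1)$.
- Suppose an annulus of modulus at least $\mu$ has complementary components $E,E'$. Then $\operatorname{dist}(E,E')\ge c(\mu)\min(\operatorname{diam}E,\operatorname{diam}E')$ in the spherical metric. If $0,\infty\in E'$, then $\log|z|$ has oscillation at most $C(\mu)$ on $E$.

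**(D) Hyperbolic maps** (see [M1, MSS]). Let $f$ be hyperbolic.

- Its Julia set has zero area.
- Every Fatou component eventually maps into one of finitely many attracting cycles of components. Each of these cycles contains a critical point.
- If the closure of a rectifiable path avoids the closure of the postcritical set, then the spherical lengths of its lifts under $f^n$ tend to $0$.
- Any two maps in one hyperbolic component are conjugate near their Julia sets by a homeomorphism of the sphere.

## 3. Thin parts of a finitely connected domain

Let $S$ be the complement in the sphere of $k\ge3$ disjoint non-separating continua, none of them a point. Each is surrounded by a *peripheral geodesic* of $S$. The annulus between the continuum and this geodesic is its *funnel*. The complement of the funnels is the compact *core*, which has area $2\pi(k-2)$.

In the universal cover, the funnels lift to half-planes with disjoint closures, which we call *boundary half-planes*. An *arc* is a proper path $\mathbb R\to S$. Each end of a lifted arc eventually stays in one boundary half-plane. In this way, proper homotopy classes of arcs correspond to ordered pairs $(P,P')$ of boundary half-planes modulo the deck group. An arc is *essential* if $P\ne P'$, that is, if it cannot be properly homotoped into a funnel.

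For $P\neq P'$, identify the universal cover with $\mathbb B$ so that their ideal arcs are $(-T,T)\pm i\pi/2$. This determines $T=T(P,P')$. A computation in the coordinate $e^\zeta$ gives, for $x$ on the axis,
$$\sinh\operatorname{dist}(x,P)=\sinh\operatorname{dist}(x,P')=\frac{\cosh x}{\sinh T}\ge e^{|x|-T}.\tag{3.1}$$

**Lemma 3.1.** *There are absolute constants $c,C$ with the following properties. Call a pair $(P,P')$ and its arcs* wide *if $T>c+1$, and in that case put $Q(P,P')=\{|x|<T-c\}\subset\mathbb B$.*

*(a) The sets $Q(P,P')$ project injectively to $S$. Their images, called* strips*, are disjoint for different unoriented classes.*

*(b) There are at most $Ck$ wide classes.*

*(c) The peripheral geodesics meet each strip in two graphs over its $x$-interval. These lie within distance $1$ of the axis and have length element at most $2\,dx$. Outside the strips, the peripheral geodesics have total length at most $Ck$.*

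*Proof.* Let $p$ be a point of the axis with $|p|<T-c$. In the disc model centered at $p$, the ideal arcs of $P$ and $P'$ tend to complementary half-circles as $c\to\infty$, uniformly in $T$ and $p$. So we can fix $c$ such that the vertical through $p$ crosses $\partial P$ and $\partial P'$ within $1/10$ of $p$, and so nearly orthogonally that:

- the length elements of $\partial P$ and $\partial P'$ at the crossings are at most $2\,dx$;
- the parts of the vertical in $P$ and $P'$ have nearest-point projections to $\partial P$ and $\partial P'$ within $1/5$ of $p$.

No point is within $1/2$ of three boundary half-planes, since each would subtend a visual angle greater than $2\pi/3$. Hence the vertical meets no third closed boundary half-plane. The nearest-point retraction onto the lifted core sends the vertical to points within $1/2$ of both $P$ and $P'$. Thus each point of $Q(P,P')$ determines the unordered pair $\{P,P'\}$. A deck transformation preserving this pair fixes the midpoint of the common perpendicular, so it is trivial. This proves (a) and the description of the graphs in (c).

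By (3.1), a ball of fixed radius about the axis point $T-c-\frac12$ lies in both $Q(P,P')$ and the lifted core. Comparing areas gives (b).

Choose $\varepsilon>0$ with $\sinh\varepsilon<e^{-c-1}$. Suppose $z\in\partial P$ is within $\varepsilon$ of another boundary half-plane $P'$. The axis separates $P$ from $P'$, so the projection of $z$ to the axis is within $\varepsilon$ of $P$. By (3.1), the pair is wide and $z\in Q(P,P')$.

At all remaining points of the peripheral geodesics, the inward normal segments of length $\varepsilon/2$ lie in the core and are pairwise disjoint. These points therefore have total length at most $4\pi(k-2)/\varepsilon$. ∎

**Lemma 3.2.** *There is an absolute constant $w$ with the following property. Let $h$ be a holomorphic map from a rectangle $\{a<x<a+w\}\subset\mathbb B$ to $S$. Suppose $h(x+iy)$ leaves every compact subset of $S$ as $y\to\pm\pi/2$, locally uniformly in $x$. If the images of the verticals are essential arcs, then they are wide.*

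*Proof.* Lift $h$ to the unit disc. Near the two horizontal sides, the lift lies in distinct boundary half-planes $P,P'$ and tends to the unit circle. By reflection, it extends to the double of the rectangle along these sides, which is an annulus of modulus $w/2\pi$.

The extension takes values in the double of the disc along the ideal arcs of $P$ and $P'$. This is an annulus whose modulus is a finite increasing function of $T(P,P')$. The map sends a generator of the fundamental group to a generator. By the Schwarz lemma, the target has modulus at least $w/2\pi$. For large $w$ this forces $T>c+1$. ∎

## 4. Preimages of holes run along the strips

From now on $\mathcal H$ is as in Theorem B and $f\in\mathcal H$.

The map $f$ sends each class onto a class of the same order. This is clear in order $0$. If it holds in one order, then the preimage of a cluster is the union of the finitely many clusters mapping onto it. Chains of clusters therefore lift from any starting cluster, which gives the statement in the next order. In particular, the preimage of a hole is a finite disjoint union of holes.

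Let $\mathcal K_0$ be the set of holes meeting the postcritical set. It is finite and forward invariant, and every hole eventually maps into it. The closure of the postcritical set lies in the interior of its union. Put
$$\mathcal K_m=\{V:f^m(V)\in\mathcal K_0\},\qquad S_m=\widehat{\mathbb C}\setminus\bigcup_{V\in\mathcal K_m}V.$$
Then $S_{m+1}\subset S_m$, and $f:S_{m+1}\to S_m$ is a covering of degree $d$ between connected domains.

We have $\mathcal K_1\ne\mathcal K_0$. Otherwise finitely many disjoint holes would contain the dense Fatou set and hence cover the sphere. Since $|\mathcal K_1|-2=d(|\mathcal K_0|-2)$, it follows that $|\mathcal K_0|\ge3$.

The conjugacies in (D) identify the clusters of different maps in $\mathcal H$, respecting intersections, dynamics and degrees. They therefore identify the families $\mathcal K_m$.

For $V\in\mathcal K_m$, let $\gamma_m(V)$ be its peripheral geodesic in $S_m$. Let $\Delta_m(V)\supset V$ be the Jordan domain it bounds. The covering $f$ is a local isometry and sends funnels to funnels. Thus $f:\Delta_{m+1}(V)\to\Delta_m(f(V))$ is proper, of degree $\deg(f|_V)$. Define
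$$L=L(f)=\sum_{V\in\mathcal K_0}\operatorname{length}_{S_0}\gamma_0(V).$$
The peripheral geodesics of $S_m$ have total length $d^mL$.

Let $N=N(m)$ be a positive integer bounding the number of wide classes of $S_m$. By Lemma 3.1, it can be chosen independently of $f$.

**Lemma 4.1.** *No rectangle $\{a<x<a+w\}$ in a strip of $S_m$ is contained in $S_{m+N}$.*

*Proof.* Suppose one is, and let $b_0$ be one of its verticals. It is an essential arc of $S_m$, hence also of $S_{m+j}$ for $0\le j\le N$. Since $f^j:S_{m+j}\to S_m$ is a covering, $b_j=f^j\circ b_0$ is essential in $S_m$. By Lemma 3.2 it is wide. So $b_i$ and $b_j$ have the same class in $S_m$ for some $i<j$. Put $g=f^{j-i}$.

Every arc $b$ in this class has a $g$-lift in the same class. Indeed, lift a proper homotopy from $b_j$ to $b$, starting at $b_i$. The lifted homotopy lies in $S_{m+j-i}\subset S_m$. Its ends stay at the holes where $b_i$ ends, which belong to $\mathcal K_m$. So it is a proper homotopy in $S_m$.

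Start with an arc of finite spherical length in this class and lift repeatedly. By (D), we obtain essential arcs of $S_m$ of arbitrarily small length. But a sufficiently short arc lies in a funnel, because $\Delta_m(V)$ is a neighborhood of $V$. This is a contradiction. ∎

For fixed $m$, call the holes in $\mathcal K_{m+N}\setminus\mathcal K_m$ *new*, and let $Z\subset S_m$ be their union.

**Lemma 4.2.** *There is $C=C(\mathcal H,m)$ such that the following hold.*

*(a) For every $R>0$, the points of the peripheral geodesics of $S_m$ at $S_m$-distance greater than $R+1$ from $Z$ have total length at most $C+CL/\cosh R$.*

*(b) If every new hole has a lift of diameter at most $D$ to the universal cover of $S_m$, then $L\le C(D+1)$.*

*Proof.* Let $n$ be the number of new holes, and fix a strip $\{|x|<t\}$. Call $x$ *free* if the vertical over $x$ misses $Z$. The free set is open. A new hole that meets the rectangle between two free verticals is contained in that rectangle. Since the strip is embedded, the free set has at most $n+1$ components. By Lemma 4.1, its measure is at most $(n+1)w$.

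(a) Suppose the vertical over $x$ meets a new hole $V$ at distance greater than $R$ from the axis. Continue along it away from the axis. It tends to a hole in $\mathcal K_m$, so it crosses $\gamma_{m+N}(V)$, still at distance greater than $R$ from the axis.

The curves $\gamma_{m+N}(V)$ have total $S_m$-length at most $d^{m+N}L$. By (2.1), the set of such $x$ has measure at most $d^{m+N}L/\cosh R$. For every other non-free $x$, the axis point is within $R$ of $Z$. The two points of the peripheral geodesics over $x$ are then within $R+1$ of $Z$. Now sum over the strips using Lemma 3.1.

(b) A new hole meeting $\{|x|<t-D\}$ lies in the strip, and its $x$-projection has length at most $D$. Hence
$$2t\le 2D+(n+1)w+nD.$$
Lemma 3.1 again gives the result. ∎

## 5. A hyperbolic disc around each hole

For $V\in\mathcal K_m$, let $A_m(V)\to S_m$ be the annular cover associated with $\gamma_m(V)$. The funnel $\Delta_m(V)\setminus V$ lifts isomorphically onto one half of $A_m(V)$. Glue $\Delta_m(V)$ to $A_m(V)$ along this funnel. The result is a simply connected Riemann surface with a holomorphic projection:
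$$D_m(V)=A_m(V)\cup V,\qquad \pi_m:D_m(V)\to S_m\cup V.$$
It is a hyperbolic disc, since $\pi_m$ omits the other holes of $\mathcal K_m$. Write $\rho_m$ and $\operatorname{diam}_m$ for distance and diameter in it.

Lifting to the annular covers gives two kinds of maps.

- The inclusion $S_{m+j}\subset S_m$ induces a holomorphic map $\iota:D_{m+j}(V)\to D_m(V)$. It is the identity near $V$ and satisfies $\pi_m\circ\iota=\pi_{m+j}$. In particular, $\rho_m\le\rho_{m+j}$ on $V$.
- The iterate $f^j$ induces a proper holomorphic map $D_{m+j}(V)\to D_m(f^j(V))$ of degree $\deg(f^j|_V)$. It equals $f^j$ on $V$, and $V$ is the full preimage of $f^j(V)$.

The first map strictly contracts distances that are at least a fixed multiple of $L$.

**Lemma 5.1.** *Given $m$ and $s>0$, there are $\eta>0$ and $L_*$, independent of $f\in\mathcal H$, with the following property. If $L\ge L_*$, $V\in\mathcal K_m$, and $z,z'\in V$ satisfy $\rho_m(z,z')\ge sL$, then*
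$$\rho_{m+N(m)}(z,z')\ge(1+\eta)\rho_m(z,z').$$

*Proof.* Identify $D_m(V)$ with $\mathbb B$ so that $z=0$ and $z'=\ell\ge sL$. Let $\gamma$ be the core curve of $A_m(V)$, and put $\widetilde Z=\pi_m^{-1}(Z)$. Since $V$ is connected and $\gamma$ surrounds it, every vertical over $[0,\ell]$ meets $\gamma$.

Lengths in $D_m(V)$ are at most lengths in $A_m(V)$, which equal lengths in $S_m$. In particular, $\gamma$ has length at most $d^mL$. Discard from $\gamma$ the points farther than $R$ from the axis and the points farther than $R+1$ from $\widetilde Z$. By (2.1) and Lemma 4.2(a), the discarded points project to a subset of the axis of measure at most
$$C+(C+d^m)L/\cosh R.$$
Choose $R$ and $L_*$ so that this is at most $sL/2$ whenever $L\ge L_*$. Then
$$X=\{x\in[0,\ell]:\operatorname{dist}(x,\widetilde Z)\le2R+1\}$$
has measure at least $\ell/2$.

The map $\iota:D_{m+N}(V)\to\mathbb B$ omits $\widetilde Z$. Put $u=x\circ\iota$, so that $\|du\|\le1$ everywhere. If $u(\zeta)\in X$, then $\iota(\zeta)$ is either at distance at least $1$ from the axis or within $2R+2$ of $\widetilde Z$. By (2.1) and (A),
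$$\|du\|_\zeta\le\tau:=\max\{1/\cosh1,\ \theta(2R+2)\}<1.$$
Along any path from $z$ to $z'$ in $D_{m+N}(V)$, the function $u$ takes every value in $[0,\ell]$. The path therefore has length at least $\ell+(\tau^{-1}-1)\ell/2$. ∎

## 6. The upper bound on lengths

Suppose that $f_n\in\mathcal H$ and $L=L(f_n)\to\infty$. We identify the clusters of these maps as in §4 and usually suppress $n$.

Let $E$ be a compact subset of a fixed hole $V$, where $E$ may depend on $n$. Call $E$ *small* if
$$\operatorname{diam}_mE=o(L)\quad\text{as }n\to\infty$$
for every fixed $m$ with $V\in\mathcal K_m$. We use two elementary properties.

**(S1)** A connected union of a fixed finite number of small sets is small.

**(S2)** If $E$ is a continuum and $f^j(E)$ is small for a fixed $j$, then $E$ is small.

For (S2), apply (B) to $D_{m+j}(V)\to D_m(f^j(V))$. It shows that $E$ is covered by at most $d^j$ balls of radius $o(L)$. Since $E$ is connected, $\operatorname{diam}_mE\le\operatorname{diam}_{m+j}E=o(L)$.

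The next lemma extends (S2) to an unbounded number of pullbacks of an invariant continuum.

**Lemma 6.1.** *Fix $q\ge1$, put $F=f^q$, and let $U$ be a hole with $F(U)=U$. Let $E_0\subset U$ be a small continuum that satisfies $F(E_0)\subset E_0$ and contains a fixed point $\alpha$ of $F$. Let $E_j$ be the component of $F^{-j}(E_0)$ containing $E_0$. Then $E_\infty=\overline{\bigcup_jE_j}$ is small.*

*Proof.* We have $E_j\subset E_{j+1}\subset U$ and $F(E_{j+1})\subset E_j$. For compact $E\subset U$, put
$$\operatorname{rad}_lE=\max_{z\in E}\rho_l(\alpha,z).$$
Suppose $E_\infty$ is not small. Passing to a subsequence, we have $\operatorname{rad}_{m_0}E_\infty\ge\varepsilon L$ for some $m_0$ and $\varepsilon>0$.

*Step 1: choice of scale.* Let $a_1=\alpha,a_2,\dots,a_\delta$ be the $F$-preimages of $\alpha$ in $U$, with multiplicity. For every $l$, these same points are all the preimages of $\alpha$ under $D_{l+q}(U)\to D_l(U)$. After passing to a diagonal subsequence, all the limits
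$$\sigma_i(l)=\lim_{n\to\infty}\rho_l(\alpha,a_i)/L\in[0,\infty]$$
exist. They are nondecreasing in $l$.

Call $a_i$ *near* if $\sigma_i(l)=0$ for every $l$, and *far* otherwise. As there are finitely many indices, we can choose $m\ge m_0$ and $0<s<\varepsilon$ such that $\sigma_i(m)>5s$ for every far $a_i$.

*Step 2: no folding at this scale.* Fix $l\ge m$. We claim that, uniformly over continua $E\subset U$ containing $\alpha$,
$$\operatorname{rad}_lF(E)\le2sL\quad\Longrightarrow\quad\operatorname{rad}_{l+q}E\le\operatorname{rad}_lF(E)+o(L).\tag{6.1}$$
By (B), each $z\in E$ is within $\rho_{l+q}$-distance $\operatorname{rad}_lF(E)+\log\delta$ of some $a_i$. If $a_i$ is near, then
$$\rho_{l+q}(\alpha,z)\le\operatorname{rad}_lF(E)+o(L)\le2sL+o(L).$$
If $a_i$ is far, then $\rho_{l+q}(\alpha,z)\ge3sL-o(L)$. The error terms do not depend on $E$ or $z$. Since $E$ is connected and contains $\alpha$, only the first case occurs for large $n$. This proves (6.1).

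*Step 3: an invariant continuum of intermediate size.* Let $j=j(n)$ be the first index with $\operatorname{rad}_mE_j\ge sL$. It exists because $s<\varepsilon$. It is positive for large $n$ because $E_0$ is small. Put $E=E_j$. Then
$$F(E)\subset E,\qquad\operatorname{rad}_mF(E)<sL.$$
Applying (6.1) successively at levels $m,m+q,m+2q,\dots$ gives
$$\operatorname{rad}_{m+iq}E\le sL+o(L)$$
for each fixed $i\ge1$. Choose $i$ with $iq\ge N(m)$. Since $\operatorname{rad}_mE\ge sL$, Lemma 5.1 gives
$$\operatorname{rad}_{m+iq}E\ge(1+\eta)sL$$
for large $n$. This is a contradiction. ∎

**Proposition 6.2.** *The function $L$ is bounded on $\mathcal H$.*

*Proof.* Otherwise, take a sequence as above. We show by induction on the order that every cluster of order at most $r$ is small. Choose $q$ so that $F=f^q$ fixes every periodic Fatou component.

Let $\Omega$ be a periodic Fatou component, with attracting fixed point $\alpha$ of $F$. For the $n$-th map, choose a closed disc neighborhood $E_0\subset\Omega$ of $\alpha$ with $F(E_0)\subset E_0$ and $\operatorname{diam}_nE_0\le1$. Then $E_0$ is small. Every compact path in $\Omega$ starting at $\alpha$ is eventually mapped into $E_0$, so $\overline\Omega\subset E_\infty$. By Lemma 6.1, $\overline\Omega$ is small. By (S2), every cluster of order $0$ is small. For carpet maps, this completes the induction.

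Now suppose all clusters of order $t<r$ are small. By (S2), it suffices to treat a cluster $E$ of order $t+1$ whose class contains a periodic Fatou component. This class is $F$-invariant.

Among the clusters of order $t$ that make up $E$, choose a finite family with connected union, including all those whose classes contain periodic components. Add their forward $F$-images, of which there are finitely many. The union $E_0$ is a forward invariant continuum containing a fixed point of $F$. It is small by (S1).

Each cluster of order $t$ making up $E$ is joined to $E_0$ by a finite chain of such clusters. Some iterate $F^j$ maps the whole chain into $E_0$, so the chain lies in $E_j$. Thus $E\subset E_\infty$, and $E$ is small by Lemma 6.1. Hence every hole is small.

Finally, let $N=N(0)$ and $V\in\mathcal K_N\setminus\mathcal K_0$. The map $\pi_N$ sends the disc $D_N(V)$ into $S_0$. By the Schwarz lemma, $V$ has a lift to the universal cover of $S_0$ of diameter at most $\operatorname{diam}_NV=o(L)$. Lemma 4.2(b) now gives $L\le C(o(L)+1)$, a contradiction. ∎

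In particular, the funnels of $S_1$ have modulus at least
$$\mu_0:=\frac{\pi}{2d\,\sup_{\mathcal H}L}>0.$$

## 7. The lower bound on lengths

**Proposition 7.1.** *The lengths of closed geodesics in $S_0$, and hence in its cover $S_1$, have a positive lower bound on $\mathcal H$.*

*Proof.* Let $\Gamma$ be the set of unoriented primitive closed geodesics of $S_0$ shorter than $\varepsilon_0$, including peripheral ones. We may assume it is nonempty. Its elements are simple and disjoint, so $|\Gamma|\le2|\mathcal K_0|-3$. For $\gamma,\beta\in\Gamma$, put
$$v_\gamma=\frac{\pi}{\operatorname{length}\gamma},\qquad M_{\gamma\beta}=\sum_{\beta'}\frac1{\deg(f:\beta'\to\beta)},$$
where $\beta'$ runs over the components of $f^{-1}(\beta)$ homotopic to $\gamma$ in $S_0$. Only finitely many matrices $M$ can occur as $f$ varies in $\mathcal H$.

*The spectral radius of $M$ is less than $1$.* Otherwise there is a nonzero vector $u\ge0$ with $Mu\ge u$. After scaling $u$, choose disjoint annuli of moduli $u_\beta$ around the curves $\beta$ with $u_\beta>0$. Their preimages under $f^n$ are disjoint annuli in $S_n$. Those homotopic to $\gamma$ in $S_0$ have total modulus at least $(M^nu)_\gamma\ge u_\gamma$.

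Every noncontractible loop in $S_0$ has spherical length at least some $b=b(f)>0$. The length–area inequality gives $\operatorname{area}(S_n)\ge b^2u_\gamma$ for all $n$ and $\gamma$. But the decreasing intersection $\bigcap S_n$ lies in the Julia set, which has zero area. This is a contradiction.

*We have $v\le Mv+C\mathbf 1$, with $C$ depending only on $\mathcal H$.* Fix $\gamma\in\Gamma$; we may assume $v_\gamma$ is large. Place $0$ and $\infty$ in holes of $\mathcal K_0$ on opposite sides of $\gamma$. By (C), the collar of $\gamma$ contains a round annulus centered at $0$ of modulus $v_\gamma-O(1)$.

Each $V\in\mathcal K_1\setminus\mathcal K_0$ is separated from $0$ and $\infty$ by a funnel of modulus at least $\mu_0$. So $\log|z|$ has bounded oscillation on $V$. Delete from the round annulus all circles $|z|=t$ that meet these holes. What remains is a bounded number of round annuli in $S_1$, of total modulus at least $v_\gamma-O(1)$. They are pairwise non-homotopic in $S_1$, since a hole lies between any two.

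Consider one of them, and let $\beta'$ be the geodesic of $S_1$ in its class. Under $f$, the curve $\beta'$ covers a primitive closed geodesic $\beta$ of $S_0$, say $e$ times. The annulus has modulus at most $\pi/(e\operatorname{length}\beta)$. If $\beta\notin\Gamma$, this is at most $\pi/\varepsilon_0$. If $\beta\in\Gamma$, it equals $v_\beta/e$, which is the contribution of $\beta'$ to $(Mv)_\gamma$. Summing proves the inequality.

Since $(I-M)^{-1}=\sum_{j\ge0}M^j$ has nonnegative entries, we get $v\le C(I-M)^{-1}\mathbf1$. There are finitely many possible $M$, so $v$ is uniformly bounded. ∎

## 8. Proof of Theorem B

**Boundedness.** Normalize $f$ so that $0,1,\infty$ lie in three different holes of $\mathcal K_0$. The funnel of any $V\in\mathcal K_1$ separates it from all the other holes of $\mathcal K_1$, and hence from at least two of these three points. By (C), there is a uniform $c'>0$ such that, in the spherical metric,
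$$\operatorname{dist}(V,V')\ge c'\operatorname{diam}V\qquad(V\ne V'\text{ in }\mathcal K_1).\tag{8.1}$$

We claim that these distances have a uniform positive lower bound. Otherwise, take a sequence along which all holes of $\mathcal K_1$ converge in the Hausdorff topology and two of the limits share a point $z$. By (8.1), every hole whose limit contains $z$ shrinks to $z$. The other holes stay away from $z$, and by the normalization there are at least two of them. Hence $S_1$ contains noncontractible annuli of arbitrarily large modulus. This contradicts Proposition 7.1.

The sets $f^{-1}(0)$, $f^{-1}(1)$ and $f^{-1}(\infty)$ lie in disjoint subfamilies of $\mathcal K_1$, so they stay uniformly apart. Write
$$f=\kappa\,\frac{\ell_1\cdots\ell_d}{\ell'_1\cdots\ell'_d},$$
where the $\ell_i,\ell_i'$ are linear forms of norm one on $\mathbb C^2$. Evaluating at a point of $f^{-1}(1)$ bounds $|\kappa|$ above and below. Along any sequence, a subsequence of the constants and forms converges, and the limiting numerator and denominator have no common zero. So the normalized maps lie in a compact set of rational maps of degree $d$, and $\mathcal H$ is bounded.

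**Proof of (1).** Given distinct holes $V,V'$, let $m$ be minimal with $V,V'\in\mathcal K_m$. If $m>0$, we may assume $V\notin\mathcal K_{m-1}$. Then $f^j(V)$ contains no critical value for $j<m$, so $\deg(f^m|_V)\le d$. In all cases, $\gamma_m(V)$ has length at most $dL$. Its funnel separates $V$ from $V'$ and has modulus at least $\mu_0$.

**Proof of (2).** Let $\omega_m$ be the bounded harmonic function on $A_m(V)$ with boundary values $0$ at $V$ and $1$ at the other end. The funnel is $\{\omega_m<1/2\}$. By the maximum principle, $\omega_m\circ\iota\le\omega_{m+j}$. Hence
$$\Delta_{m+j}(V)\subset\Delta_m(V).\tag{8.2}$$

Let $U$ have period $p$. It contains a periodic Fatou component, so $\delta=\deg(f^p|_U)\ge2$. The annulus $A_0(U)$ has modulus $a\ge\pi/L$, and $A_p(U)$ has modulus $a/\delta$. The map $\iota$ between them has winding number one and preserves the inner end. So the mean of $\omega_0\circ\iota$ on the core circle of $A_p(U)$ is $1/(2\delta)$.

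Thus $\omega_p-\omega_0\circ\iota$ is a positive harmonic function with mean at least $1/4$ on that circle. The circle has length at most $\delta L$. By Harnack's inequality, the function is at least some uniform $\kappa_0>0$ there. By the maximum principle, $\omega_0\le\frac12-\kappa_0$ on $\overline{\Delta_p(U)}\setminus U$. Therefore $f^p:\Delta_p(U)\to\Delta_0(U)$ is polynomial-like, and
$$\operatorname{mod}\bigl(\Delta_0(U)\setminus\overline{\Delta_p(U)}\bigr)\ge\kappa_0a\ge\kappa_0\pi/\sup_{\mathcal H}L.$$

Its filled Julia set contains $U$. If it were larger, $\omega_0$ would attain a positive maximum on it. This is impossible, since $\omega_0\circ f^p=\omega_p>\omega_0$ on $\Delta_p(U)\setminus U$.

**Proof of (3).** Let $O$ be a cycle meeting no hole. Suppose each $z\in O$ lies in $\Delta_1(U_z)$ for some $U_z\in\mathcal K_0$. The domains $\Delta_0(U)$ are pairwise disjoint, so (8.2) gives $U_{f(z)}=f(U_z)$. In particular, these holes are periodic.

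The map $\Delta_1(U)\to\Delta_0(f(U))$ and its restriction $\Delta_{j+1}(U)\to\Delta_j(f(U))$ have the same degree. By induction, $z\in\Delta_j(U_z)$ for all $j$ and all $z\in O$. Then (2) gives $z\in U_z$, a contradiction.

So some $z\in O$ lies in the core of $S_1$, or in $\Delta_1(V)$ for some $V\in\mathcal K_1\setminus\mathcal K_0$. The core of $S_1$ has uniformly bounded diameter: its $1$-neighborhood has bounded area by Proposition 6.2, and the injectivity radius is bounded below by Proposition 7.1. For $V\in\mathcal K_1\setminus\mathcal K_0$, the closed disc $\overline{\Delta_1(V)}$ meets that core and lies in $S_0$. Its boundary has length at most $dL$, so its $S_0$-diameter is at most $dL$.

Hence $z$ lies within a uniform $S_0$-distance $R$ of $S_0\setminus S_1$. Apply (A) to the inclusion $S_1\to S_0$, and recall that $f:S_1\to S_0$ is a local isometry. It follows that $f$ expands the metric of $S_0$ by at least $1/\theta(R)$ at $z$, and by at least $1$ at every other point of $O$. This proves (3) with $\lambda=1/\theta(R)$, and completes the proofs of Theorems A and B. ∎
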